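\documentclass{amsart}

\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\vol}{\operatorname{vol}}

\title[Undecidability of the existence of cscK metrics]
{Undecidability of the existence of \\ constant scalar curvature K\"ahler metrics \\ on a toric manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that there is a smooth projective toric manifold $X$, of complex dimension ten, for which no algorithm can decide whether the first Chern class of a given ample line bundle contains a K\"ahler metric of constant scalar curvature. Moreover, the K\"ahler classes of $X$ containing such a metric do not form a semialgebraic set. Both statements also hold for extremal metrics.
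\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with Calabi's problem of determining which K\"ahler classes contain a metric of constant scalar curvature (a {\it cscK metric}), and with the question of whether this can be done by a finite computation.

For several classes of manifolds with many symmetries it can. By the theorems of Wang and Zhu (\cite{WZ}) and of Podest\`a and Spiro (\cite{PS}), a Fano toric manifold, or a Fano homogeneous toric bundle, is K\"ahler-Einstein exactly when a weighted barycenter of a polytope vanishes. For a polarized toric surface it suffices to test a functional on the convex functions with a single crease (\cite{Do1, Do2, WZh}), which is a problem of elementary real algebra. For a general polarized manifold, the existence of a cscK metric is now known to be equivalent to uniform versions of K-stability (\cite{CC, BJ, DZ, Tr}), but these involve infinitely many degenerations. The problem of turning them into a criterion that can actually be checked is the subject of Delcroix's effective form of the Yau-Tian-Donaldson conjecture (\cite{De}; see also \cite{JY}).

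We prove that no algorithmic criterion exists, even on one fixed toric manifold. Recall that a set $\KK \subset \N$ is {\it recursively enumerable} if it is the set of inputs on which some program halts, and that membership in such a set may be undecidable. For $e \in \N$ we put $\theta_e = 2^{-2^e}$.

\begin{theo}\label{main}
Let $\KK \subset \N$ be recursively enumerable. There exist a smooth projective toric manifold $X$ of complex dimension $10$, a number $\theta_* > 0$ and a polynomial map $\alpha: \R \to H^2(X,\R)$ with rational coefficients such that:
\begin{itemize}
\item[i)] for $0 < \theta \leq \theta_*$, the class $\alpha(\theta)$ is K\"ahler and its Futaki invariant vanishes;
\item[ii)] for $\theta_e \leq \theta_*$, the class $\alpha(\theta_e)$ contains a cscK metric if and only if $e \in \KK$.
\end{itemize}
\end{theo}

\begin{cor}\label{maincor}
In every dimension $n \geq 10$ there is a smooth projective toric manifold $X$ such that:
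\begin{itemize}
\item[i)] no algorithm decides, given an ample line bundle $L$ on $X$, whether $c_1(L)$ contains a cscK metric;
\item[ii)] the set of classes of cscK metrics is not semialgebraic in $H^2(X,\R)$.
\end{itemize}
The same is true with ``extremal'' in place of ``cscK''.
\end{cor}

The closest earlier result is Liu's K-polystable fivefold with no cscK metric (\cite{Liu}), which develops an example of Apostolov, Calderbank, Gauduchon and T{\o}nnesen-Friedman (\cite{ACGT}). It shows that one particular criterion fails. The obstruction there is an irrational double root of an explicit polynomial, so it is still detected by a finite computation. Corollary \ref{maincor} excludes every criterion that can be checked in this way. To our knowledge, neither of its two statements was known in any dimension. We do not know the least dimension in which they hold.

Our starting point is the reduction used in \cite{PS}. There the K\"ahler class of a flag manifold varies affinely over a moment polytope $\Delta$. After integration, all that remains of the flag manifold is a weight on $\Delta$, and the existence problem becomes a weighted problem for convex functions on $\Delta$. We use this idea in the opposite direction, choosing the weight first and then building the manifold. The flag manifold is replaced by a toric threefold whose class varies in a piecewise affine way. This allows us to prescribe, away from $\partial\Delta$, an arbitrary rational piecewise linear weight, and such weights can simulate a computer.

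In \S 2 we recall the stability criterion for toric manifolds and prove three auxiliary lemmas. In \S 3 we express the halting problem by linear equations for a sum of three functions, and in \S 4 we turn these equations into conditions on a convex function of seven variables. In \S 5 we construct the polytopes and prove Theorem \ref{main}.

\section{Notation and preliminaries}

A {\it polyhedron} is a finite intersection of half-spaces $\{\langle u, \cdot\rangle \leq h\}$ of $\R^n$ with $u \in \Z^n$ primitive. It is {\it rational} if the {\it support numbers} $h$ are rational, and it is a {\it polytope} if it is compact. A face of an $n$-dimensional polyhedron is {\it smooth} if the normals $u$ of the facets containing it are part of a basis of $\Z^n$, and {\it singular} otherwise. The polyhedron is smooth if all its faces are. In this case, small changes of the support numbers of its facets do not alter its normal fan. On a facet with normal $u$, we denote by $\sigma$ the Euclidean measure divided by $|u|$.

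A smooth polytope $P$ determines a projective toric manifold $X$, which depends only on the normal fan. It also determines the K\"ahler class $\alpha_P = \sum_F h_F [D_F]$, where $D_F$ is the divisor corresponding to the facet $F$. The {\it Donaldson functional} of $P$ is
\begin{equation}\label{don}
\LL(f) = \int_{\partial P} f\, d\sigma - A \int_P f\ , \qquad A = \frac{\sigma(\partial P)}{\vol(P)}\ .
\end{equation}
It vanishes on affine functions if and only if the Futaki invariant of $\alpha_P$ vanishes, and then every extremal metric in $\alpha_P$ is cscK. Fix an interior point $p_o \in P$, and call a continuous convex function $f$ on $P$ {\it normalized} if $f \geq f(p_o) = 0$.

The following theorem is the only analytic result we need. Necessity is due to Chen, Li and Sheng (\cite{CLS}). Sufficiency follows from the work of Chen and Cheng (\cite{CC}) together with \cite{Do1, ZZ, Hi}; see \cite{Ap} and \cite[Thm.~1.12]{Li}.

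\begin{theo}\label{criterion}
Let $P$ be a smooth rational polytope such that $\LL$ vanishes on affine functions. Then $\alpha_P$ contains a cscK metric if and only if there is $\lambda > 0$ such that $\LL(f) \geq \lambda \int_{\partial P} f\, d\sigma$ for every normalized $f$.
\end{theo}

We use it together with a compactness property from \cite[\S 5.2]{Do1}.

\begin{lem}\label{compact}
Any sequence of normalized functions $f_j$ with $\int_{\partial P} f_j\, d\sigma = 1$ has a subsequence that converges in $L^1(P)$ and locally uniformly in the interior of $P$.
\end{lem}

\begin{proof}
For $q \in \partial P$ and $0 \leq t \leq 1$ we have $0 \leq f_j(p_o + t(q-p_o)) \leq f_j(q)$. So the integral of $f_j$ over the region $t \geq 1-\eta$ is at most $C\eta$ for all $0<\eta \leq 1$, with $C$ independent of $j$. Convex functions bounded in $L^1$ subconverge locally uniformly, and the estimate upgrades this to convergence in $L^1$.
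\end{proof}

\begin{lem}\label{cuts}
Let $E \subset \R^n$ be an $n$-dimensional rational polyhedron whose singular faces are compact, and let $W$ be a bounded open neighborhood of their union. By cutting off parts of $E$ contained in $W$ with finitely many rational hyperplanes, one can obtain a smooth polyhedron. One can require that no facet of $E$ disappears, and that the new facets lie in $W$ and have arbitrarily small total $\sigma$-measure.
\end{lem}

\begin{proof}
Let $u$ be a primitive vector in the relative interior of the normal cone of a singular face. A sufficiently shallow cut with normal $u$ replaces the normal fan by its star subdivision at $u$. We first do this for all the non-smooth cones of the original fan, in order of decreasing dimension. The fan is then simplicial. Next we lower the multiplicities in the usual way (\cite[\S 2.6]{Fu}), again by star subdivisions at vectors interior to non-smooth cones. By induction, each step cuts off a compact face of codimension at least two that is contained in $W$. Hence the new facet lies in $W$ and is as small as we wish, provided the cut is shallow enough.
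\end{proof}

A {\it rational PL function} on $\R^d$ is a continuous function that is affine, with rational coefficients, on each chamber of a finite arrangement of rational hyperplanes. We call a maximum of finitely many affine functions {\it regular} if its gradients are integral and its epigraph is a smooth polyhedron. The next lemma is a lattice version of the representation of PL functions in \cite{WS}. It rests on the theorem of Knudsen, Mumford and Waterman (\cite[Ch.~III]{KKMS}): {\it some integral dilation of any finite complex of lattice polytopes can be subdivided into unimodular simplices}.

\begin{lem}\label{decomp}
Every rational PL function is a linear combination, with rational coefficients, of regular rational PL functions.
\end{lem}

\begin{proof}
Adding a large multiple of $\sum |l|$, where $l$ runs over the equations of the hyperplanes, makes the function convex. So it suffices to treat a convex function $H$, and we may multiply it by any positive integer. Its Legendre transform $H^*$ is then defined on a lattice polytope $\Pi$ and is affine on the cells of a lattice subdivision. By the theorem just quoted, we may assume that $H^*$ is affine on the maximal simplices $\Pi_1, \dots, \Pi_m$ of a unimodular triangulation of $\Pi$. For each non-empty intersection $\Pi_S = \bigcap_{i \in S} \Pi_i$, the function
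$$H_S(b) = \max_{p \in \Pi_S}\ (\langle p, b\rangle - H^*(p))$$
is regular. For given $b$ and $t$, the set $\{p \in \Pi : \langle p, b\rangle - H^*(p) \geq t\}$ is compact and convex. The additivity of the Euler characteristic therefore gives
$$1_{\{H(b) \geq t\}} = \sum_S (-1)^{|S|-1}\, 1_{\{H_S(b) \geq t\}}\ .$$
Taking $t$ very negative shows that the signs add up to $1$. Integration in $t$ then gives $H = \sum_S (-1)^{|S|-1} H_S$.
\end{proof}

\section{Counter machines and sums of three functions}

We write the points of $I = [0,1]^6$ as $x = (x_1, \dots, x_6) = (\xi_1, \xi_2, \xi_3)$, with $\xi_i \in \R^2$. A function on $I$ is {\it split} if it has the form $F_1(\xi_1) + F_2(\xi_2) + F_3(\xi_3)$.

A {\it two-counter machine} has finitely many states and two counters with values in $\N$. One state is the halting state. In any other state the machine does one of two things. Either it increases a counter by one and passes to a prescribed state, or it tests whether a counter is zero, decreases it by one if it is not, and passes to a state that depends on the outcome. Minsky proved (\cite[Ch.~14]{Mi}) that {\it for every recursively enumerable $\KK$ there is such a machine which, started in state $1$ with counters $(2^e, 0)$, halts if and only if $e \in \KK$}. From now on $\KK$ is fixed. The simulation of machines by piecewise affine maps, used in the next proof, goes back to \cite{Mo, KCG}.

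\begin{prop}\label{machine}
There exist rational polytopes $U_1, \dots, U_{j_o} \subset (0,1)^6$ of dimension at most two, numbers $c_j \in \{0,1\}$, an affine path $x: [0,1] \to (0,1)^6$ with rational coefficients and a split function $E_o$ of class $C^2$ such that:
\begin{itemize}
\item[i)] $E_o = c_j$ on each $U_j$, and $E_o(x(\theta_e)) \neq 0$ if and only if $e \in \KK$;
\item[ii)] if $t \in \R$ and $E$ is a bounded split function with $E = t c_j$ on each $U_j$, then $E(x(\theta_e)) = t E_o(x(\theta_e))$ for all $e$.
\end{itemize}
\end{prop}

\begin{proof}
We represent state $q$ with counters $(m,n)$ by the point $(3q, 0) + (2^{-m}, 2^{-n})$ of the square $(3q,0) + [0,1]^2$. Let $R_0$ be the square of the halting state. To a state that increases a counter we associate its whole square. To a state that tests a counter we associate the two parts of its square where the corresponding coordinate of $[0,1]^2$ equals $1$ or lies in $[0,1/2]$. This gives pairwise disjoint rational polytopes $R_0, R_1, R_2, \dots$. On $R_k$, $k \geq 1$, one step of the machine is given by a rational affine map $T_k$ that takes $R_k$ into one of the squares. The input $e$ is represented by $u_e = (3 + \theta_e, 1)$.

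Suppose that a bounded function $F$ satisfies
\begin{equation}\label{value}
F = t \ \text{ on } R_0\ , \qquad F = 2^{-N} F \circ T_k \ \text{ on } R_k \quad (k \geq 1)\ .
\end{equation}
By iteration, $F(u_e) = 2^{-Nr} t$ if the machine halts after $r$ steps, and $F(u_e) = 0$ if it never halts.

Choose smooth functions $\chi_k$, equal to $1$ on $R_k$, with disjoint supports contained in a rational rectangle $\Omega$ that also contains all the squares. For a large integer $N$, the map
$$F \longmapsto \chi_0 + 2^{-N} \sum_{k \geq 1} \chi_k \cdot (F \circ T_k)$$
is a contraction of the space of functions on $\R^2$ with bounded continuous derivatives up to order two. Its fixed point $F_o$ is supported in $\Omega$ and solves \eqref{value} with $t = 1$.

Take $v \in \Q^2$ such that the rectangles $\Omega + iv$, $0 \leq i < N$, are disjoint. Take a rational point $O$ outside them, and a rational square $\Sigma$ containing them and $O$. The polytopes $U_j$ are the following sets of triples:
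\begin{itemize}
\item[a)] $(\xi, O, \xi)$ with $\xi \in \Sigma$, and $(O, \xi, \xi)$ with $\xi \in \Sigma$;
\item[b)] $(\xi + iv,\ \xi + iv,\ \xi + (i+1)v)$ with $\xi \in \Omega$, for $0 \leq i \leq N-2$;
\item[c)] $(\xi + (N-1)v,\ \xi + (N-1)v,\ T_k \xi)$ with $\xi \in R_k$, for $k \geq 1$;
\item[d)] $(\xi, O, O)$ with $\xi \in R_0$.
\end{itemize}
We put $c_j = 1$ in case d) and $c_j = 0$ otherwise. We also put $x(\theta) = ((3+\theta, 1), O, O)$ and
$$E_o = \Phi(\xi_1) + \Phi(\xi_2) - \Phi(\xi_3)\ , \qquad \Phi(\xi) = \sum_{i=0}^{N-1} 2^i F_o(\xi - iv)\ .$$
Then i) holds.

Let $E = \sum F_i(\xi_i)$ be as in ii). By a), $E(O,O,O) = 0$, so we may assume $F_i(O) = 0$ for all $i$. Then a) gives $F_1 = F_2 = -F_3$ on $\Sigma$, and b), c), d) show that $F_1$ solves \eqref{value}. Since $E(x(\theta_e)) = F_1(u_e)$, this proves ii). Finally, a rational affine change of coordinates in $\R^2$ moves $\Sigma$ into $(0,1)^2$.
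\end{proof}

\section{Convex functions that are affine along families of segments}

We now work in $\R^7$, with coordinates $b = (x,y) \in \R^6 \times \R$ and the norm $\|b\| = \max_a |b_a|$. For a $7$-dimensional rational polytope $K = \bigcap \{l_a \geq 0\}$, we denote by $\beta_K$ the multiple of $\max(0, \min_a l_a)$ with integral one. It is a rational PL function, positive exactly on the interior of $K$.

\begin{definition}
A {\it tube} is a pair $(K, \phi)$, where $K$ is as above and $\phi$ is a rational affine map of $\R^7$ such that $\phi$ and $\mathrm{id} + \phi$ are invertible. Its {\it segments} are the segments $[b, \phi(b)]$ with $b \in K$, and we also call their union the tube. Its {\it functional} is
$$J(g) = \int \beta_K(b) \left( g(b) + g(\phi(b)) - 2 g\Big(\frac{b + \phi(b)}{2}\Big) \right) db\ .$$
\end{definition}

For a continuous convex function $g$ we have $J(g) \geq 0$, with equality if and only if $g$ is affine on every segment of the tube. By a change of variables, $J(g)$ is the integral of $g$ against a rational PL function supported in the tube.

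For $\theta \in [0,1]$, we add to the data of Proposition \ref{machine} the polytope $U_0 = \{x(\theta)\}$, with $c_0 = 0$. For each $j \geq 0$ we choose a $6$-dimensional rational polytope $V_j \subset I$ having $U_j$ as a face. We also choose a rational affine function $d_j$ with $0 \leq d_j \leq 1/4$ on $V_j$, which vanishes there exactly on $U_j$. For $j = 0$ these choices are made at $\theta = 0$ and then translated by $x(\theta) - x(0)$; we take $V_0$ so small that it stays in $I$.

Given a rational $\delta \in (0, 1/4]$, we consider the following tubes for each of the two signs $\pm$, writing $s = \pm y$.
\begin{itemize}
\item[(T1)] $K = \{x \in I_\pm,\ 1 \leq s \leq 5/4\}$, and $\phi$ adds $3/4$ to $s$. Here $I_+$ and $I_-$ are obtained from $I$ by extending the range of $x_1$ and of $x_2$, respectively, to $[0,20]$.
\item[(T2)] For each $j \geq 0$: $K = \{x \in V_j,\ 0 \leq \pm(y + \delta c_j) - d_j(x) \leq 1/2\}$, and $\phi$ adds $1$ to $s$.
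\item[(T3)] $K = \{\xi_1 \in [0, s/2]^2,\ \xi_2, \xi_3 \in [0,1]^2,\ 2 \leq s \leq 8/3\}$, and $\phi$ multiplies $\xi_1$ and $s$ by $3/2$.
\item[(T4)] $K = \{\xi_1 \in [0,2]^2,\ \xi_2 \in [0, s/4]^2,\ \xi_3 \in [0,1]^2,\ 4 \leq s \leq 16/3\}$, and $\phi$ multiplies $\xi_2$ and $s$ by $3/2$.
\end{itemize}
Let $\JJ_\theta$ be the sum of their functionals. Only the two tubes (T2) with $j = 0$ depend on $\theta$, and they move by translation. Hence
\begin{equation}\label{density}
\JJ_\theta(g) = \int g(b) \left( w'(b) + w''(b - \theta \mathbf{v}) \right) db
\end{equation}
for fixed rational PL functions $w'$, $w''$ and a fixed $\mathbf{v} \in \Q^7$.

We also need conditions far from the origin. Put
$$\ell_1 = 100(x_1 - 10) + y\ , \qquad \ell_2 = 100(x_2 - 10) - y\ ,$$
$$\ell_a = 100(b_a - 10) \quad (3 \leq a \leq 7)\ , \qquad \ell_0 = -100(b_1 + \dots + b_7 + 10)\ ,$$
and $\ell = \max_i \ell_i$. Since $\max(b_1, \dots, b_7, -\sum b_a) \geq \|b\|/7$, we have
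\begin{equation}\label{proper}
\ell(b) \geq 13 \|b\| - 1000\ .
\end{equation}
In particular, the eight gradients $\nabla \ell_i$ are affinely independent. The sets $\{\ell = \ell_i\}$ are simplicial cones whose common apex $o$ is the minimum point of $\ell$, and any two of them share a facet. We set
$$S = \{\ell \leq 500\}\ , \qquad C_i = \{\ell = \ell_i \geq 500\} \quad (0 \leq i \leq 7)\ .$$
The set $S$ is a simplex with $o$ in its interior.

\begin{prop}\label{convex}
For $\delta$ small enough, the following holds for every $e$, with $\theta = \theta_e$.
\begin{itemize}
\item[i)] If $e \notin \KK$, there is a convex function $g$ on $\R^7$ with $\JJ_\theta(g) = 0$ and $g = \ell$ outside $S$.
\item[ii)] Let $e \in \KK$, and let $g$ be convex on an open convex set $W$ containing $S$ and the tubes. If $\JJ_\theta(g) = 0$ and $g$ is affine on each $C_i \cap W$, then $g$ is affine.
\end{itemize}
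\end{prop}

\begin{proof}
i) Write $E_o = \sum F_i(\xi_i)$, and fix $C$ so that the six functions $A_i^\pm = \delta (C |\xi|^2 \pm F_i)$ are convex on $[0,1]^2$. For any one of them, say $A$, define
$$\hat A(\xi, r) = \max_{v \in [0,1]^2} \left( r A(v) + \langle \nabla A(v), \xi - r v\rangle \right)\ , \qquad (\xi, r) \in \R^2 \times \R\ .$$
This function is convex, vanishes at the origin and has Lipschitz constant $O(\delta)$. Moreover $\hat A(rv, r) = r A(v)$ for $r \geq 0$ and $v \in [0,1]^2$. With $s = \pm y$, put
\begin{align*}
g_\pm^0 &= \hat A_1^\pm(\xi_1, 1) + \hat A_2^\pm(\xi_2, 1) + \hat A_3^\pm(\xi_3, 1) + s\ ,\\
g_\pm^1 &= \hat A_1^\pm(\xi_1, s/2) + \hat A_2^\pm(\xi_2, 1) + \hat A_3^\pm(\xi_3, 1) + 2s - 2\ ,\\
g_\pm^2 &= \hat A_1^\pm(\xi_1, 2) + \hat A_2^\pm(\xi_2, s/4) + \hat A_3^\pm(\xi_3, 1) + 3s - 6\ ,
\end{align*}
and let $g_\pm$ be the maximum of these three functions. We claim that $g = \max(g_+, g_-, \ell)$ has the required properties.

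For small $\delta$, the difference $g_\pm^1 - g_\pm^0$ has the sign of $s - 2$, and $g_\pm^2 - g_\pm^1$ has the sign of $s - 4$. So, on the tubes with sign $\pm$, the function $g_\pm$ equals $g_\pm^0$ on (T1) and (T2), $g_\pm^1$ on (T3), and $g_\pm^2$ on (T4). In each case it is affine on the segments. For small $\delta$ we also have
\begin{equation}\label{near}
\left| g_\pm - \max(s,\ 2s-2,\ 3s-6) \right| \leq (1 + \|b\|)/100\ .
\end{equation}
All tubes lie in $\|b\| \leq 20$, so $g_\pm > g_\mp$ on the tubes (T1), (T3), (T4) with sign $\pm$. On the tubes (T2) we have $x\in I$ and $|y| \leq 2$, so $g_+ - g_- = 2\delta E_o + 2y$. On those with sign $\pm$ this gives
$$g_\pm - g_\mp \geq 2 d_j - 2\delta\, |E_o - c_j|\ .$$
Now $E_o = c_j$ on $U_j$, and this includes $j = 0$ because $e \notin \KK$. Also, $E_o$ is Lipschitz, and on $V_j$ the function $d_j$ dominates a fixed positive multiple of the distance from $U_j$. So the right hand side is non-negative once $\delta$ is below a bound that does not depend on $e$.

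On the tubes, $\max(g_+, g_-) \geq -1$ and all the $\ell_i$ are at most $-200$, with two exceptions: $\ell_1$ on the tube (T1) with sign $+$, and $\ell_2$ on the tube (T1) with sign $-$. On these two tubes $g$ equals $\max(g_+^0, \ell_1)$ and $\max(g_-^0, \ell_2)$ respectively, and each of these is the sum of $s$ and a function of $x$. Thus $\JJ_\theta(g) = 0$. Finally, \eqref{near} and \eqref{proper} give
$$g_\pm \leq 4\|b\| + 1 \leq \tfrac{4}{13}(\ell + 1000) + 1\ ,$$
and this is less than $\ell$ where $\ell \geq 500$.

\smallskip
ii) Let $a_i$ be the affine function that equals $g$ on $C_i \cap W$. By continuity, $a_i - a_k = t_{ik}(\ell_i - \ell_k)$ for some numbers $t_{ik}$. These all have the same value $t$, because the $\nabla \ell_i$ are affinely independent. After subtracting an affine function, we may assume that $g = t\ell$ on $W \setminus S$.

We will use the following fact. Suppose that $g$ is affine on the segment from $(Mx, y_0)$ to $(M'x, y_1)$ for all $x$ in a box, where $M$ and $M'$ are positive diagonal matrices. An affine function supporting $g$ at the midpoint of such a segment also supports $g$ at both ends. Therefore the convex functions $G(x) = g(Mx, y_0)$ and $G'(x) = g(M'x, y_1)$ satisfy
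\begin{equation}\label{gradients}
M^{-1} \nabla G = M'^{-1} \nabla G' \qquad \text{almost everywhere}\ .
\end{equation}
Note also that, in each of our tubes, the segments lying on a given line overlap, so $g$ is affine on their union.

By (T1) and \eqref{gradients}, the derivative $\partial g/\partial y$ is constant on each of the two boxes $\{x \in I_\pm,\ 1 \leq \pm y \leq 2\}$. These meet the interiors of $C_1$ and of $C_2$ respectively, so the constants are $\pm t$. Hence
\begin{equation}\label{slabs}
g(x,y) = G_\pm(x) \pm t y \qquad \text{for } x \in I\ ,\ \ 1 \leq \pm y \leq 2\ .
\end{equation}
Write $G$ for either of $G_\pm$, and $\nabla_i$ for the gradient in $\xi_i$. By (T3), (T4) and \eqref{gradients}, the functions $g(2\xi_1, \xi_2, \xi_3, \pm 4)$ and $g(2\xi_1, 2\xi_2, \xi_3, \pm 8)$ on $I$ have gradients
$$(2\nabla_1 G,\ \nabla_2 G,\ \nabla_3 G) \qquad \text{and} \qquad (2\nabla_1 G,\ 2\nabla_2 G,\ \nabla_3 G)\ .$$
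Distributional derivatives commute. So the first formula gives $\nabla_1 \nabla_2 G = \nabla_1 \nabla_3 G = 0$, and the second gives $\nabla_2 \nabla_3 G = 0$. Thus $G_+$, $G_-$ and $E = (G_+ - G_-)/2\delta$ are split.

For $x \in U_j$, the tubes (T2) show that both formulas \eqref{slabs} remain valid up to the point $y = -\delta c_j$. Comparing them at that point, we get $E = t c_j$ on $U_j$ for all $j \geq 0$. By Proposition \ref{machine},
$$0 = E(x(\theta_e)) = t E_o(x(\theta_e))\ ,$$
and so $t = 0$, since $e \in \KK$. Thus $g$ vanishes on $W \setminus S$. A local minimum of a convex function is global, so $g \geq 0$. On the other hand, $g \leq 0$ on $S$ by convexity. Hence $g = 0$.
\end{proof}

From now on, $\delta$ is fixed as in Proposition \ref{convex}.

\section{The reduction of the Donaldson functional to a weighted functional in seven variables and the proof of Theorem \ref{main}}

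We first construct the toric threefold that takes the place of the flag manifold of \cite{PS}. Its essential property is that $\sigma(\partial Q) - \vol(Q)$ is a {\it linear} function of many support numbers, with coefficients of either sign. The radial estimate in the proof is that of Zhou and Zhu (\cite{ZZ}).

\begin{lem}\label{fiber}
Let $s_1, \dots, s_m \in \{\pm 1\}$. There is a smooth rational polytope $Q = -Q \subset \R^3$ having $2m$ pairwise disjoint facets, with normals $\pm u_1, \dots, \pm u_m$, with the following properties. Call these facets {\rm special}, and let $Q(t)$ be obtained from $Q$ by lowering the support numbers of $\pm u_k$ by $t_k$. Then, for all $t$ in a neighborhood of $0 \in \R^m$:
\begin{itemize}
\item[i)] $\sigma(\partial Q(t)) - \vol(Q(t)) = 4 \sum_k s_k t_k$;
\item[ii)] if $\sigma'$ is obtained from $\sigma$ by multiplying it by positive constants on the special facets, then
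$$\int_{\partial Q(t)} \varphi\, d\sigma' - \int_{Q(t)} \varphi\ \geq\ \kappa \int_{Q(t)} \varphi$$
for all continuous convex $\varphi \geq \varphi(0) = 0$, with $\kappa > 0$ independent of $t$ and $\varphi$.
\end{itemize}
\end{lem}

\begin{proof}
For a small rational $a > 0$, let $\Pi$ be the polygon in the $(z_1, z_3)$-plane that is symmetric in both axes and whose vertices in the first quadrant are
$$(3, a)\ , \quad (3 - a, 2a)\ , \quad (3 - 3a, 3a)\ , \quad (6a, 1)\ .$$
Its normals in that quadrant are $(1,0)$, $(1,1)$, $(1,2)$, $(1,3)$, $(0,1)$, with support numbers $3$, $3+a$, $3+3a$, $3+6a$, $1$. In particular, $\Pi$ is smooth. For $c$ near $3$, let
$$B = \{|z_1| \leq 3,\ |z_2| \leq c,\ |z_1 + z_2| \leq c\}\ , \qquad Q = \{z : (z_1, z_3) \in \Pi,\ (z_1, z_2) \in B\}\ .$$
The number $\sigma(\partial Q) - \vol(Q)$ is an affine function of $c$ with rational coefficients. As $a \to 0$ it tends to $(8c + 6) - (12c - 6) = 12 - 4c$. We fix $a < 1/12$ so small that its zero lies in $(11/4, 13/4)$.

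Next we modify $B$ by small rational corner cuts near $(0,c)$, and symmetrically near $(0,-c)$, all inside the strip $|z_1| < 6a$. A cut at a corner with normals $u, u'$ inserts the normal $u + u'$ and preserves smoothness. We first create $m$ distinct corners, and let $u_k = u + u'$ be the normal inserted by cutting the $k$-th one. If $s_k = 1$, we also insert $2u + u'$ and $u + 2u'$. The edges with normals $\pm u_k$ are then pairwise disjoint, and the two normals adjacent to $u_k$ add up to $(2 + s_k) u_k$. If the cuts are small enough, there is still a rational $c \in (5/2, 7/2)$ for which $\sigma(\partial Q) = \vol(Q)$, and we fix this value.

At a vertex of $Q$ with $|z_1| < 6a$, the normals are two consecutive normals of $B$ and $(0,0,\pm 1)$. At any other vertex, they are two consecutive normals of $\Pi$ and a vector whose second component is $\pm 1$. So $Q$ is smooth.

The part of $Q(t)$ with $|z_1| > 6a$ does not depend on $t$. The part with $|z_1| \leq 6a$ is a prism $B' \times [-1,1]$, whose volume equals the measure of the two facets $z_3 = \pm 1$. Hence the variation of $\sigma(\partial Q(t)) - \vol(Q(t))$ is twice the variation of $\sigma(\partial B)$. Lowering the support number of $u_k$ by $t_k$ increases the $\sigma$-length of its edge by $(2 + s_k) t_k$ and decreases that of each neighbor by $t_k$. The same holds for $-u_k$, and i) follows.

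For ii), convexity in $z_3$ shows that the integral of $\varphi$ over the prism is at most its integral over the facets $z_3 = \pm 1$. The rest of $Q(t)$ lies in the cone with vertex $0$ over $\partial' = \partial Q(t) \cap \{|z_1| > 6a\}$, and the support numbers along $\partial'$ are at most $7/2$. Since $\varphi(rz) \leq r\varphi(z)$ for $0 \leq r \leq 1$, the integral of $\varphi$ over this cone is at most
$$\frac{7}{2} \int_0^1 r^3\, dr \int_{\partial'} \varphi\, d\sigma = \frac{7}{8} \int_{\partial'} \varphi\, d\sigma\ .$$
So the left hand side in ii) is at least $\frac18 \int \varphi\, d\sigma'$, where the integral is taken over all facets other than $z_3 = \pm 1$. By convexity in $z_2$, this dominates a fixed positive multiple of $\int_{Q(t)} \varphi$.
\end{proof}

We can now realize the conditions of \S 4 by a Donaldson functional. The device of making a boundary measure small by means of many cuts comes from \cite[\S 7.2]{Do1}.

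\begin{prop}\label{realization}
There exist numbers $\varepsilon, \theta_*, \kappa > 0$, a polytope $\Delta \subset \R^7$ containing $S$ and the tubes in its interior, interior points $p_i$ of $C_i \cap \Delta$, and smooth polytopes
$$P_\theta = \{(\varepsilon b, z) : b \in \Delta,\ z \in Q_{\theta, b}\} \subset \R^7 \times \R^3\ , \qquad 0 < \theta \leq \theta_*\ ,$$
with three-dimensional fibers $Q_{\theta,b} = -Q_{\theta,b}$, such that the following holds.
\begin{itemize}
\item[i)] The $P_\theta$ have the same normal fan, and their support numbers are polynomials in $\theta$ with rational coefficients. Moreover $\sigma(\partial P_\theta) = \vol(P_\theta)$.
\item[ii)] Let $f$ be continuous and convex on $P_\theta$, put $g(b) = f(\varepsilon b, 0)$, and let $a_i$ be an affine function supporting $g$ at $p_i$. Then
\begin{equation}\label{keyineq}
\LL(f) \geq \kappa \left( \int_{P_\theta} (f - g) + \JJ_\theta(g) + \sum_{i=0}^7 \int_{C_i \cap \Delta} (\ell - 500)(g - a_i)\, db \right)\ .
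\end{equation}
\item[iii)] If in addition $f$ does not depend on $z$, $\JJ_\theta(g) = 0$ and $g$ is affine on each $C_i \cap \Delta$, then $\LL(f) = 0$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Step 1: the weight.} Fix a rational cube $\Delta_o$, centered at $0$, whose interior contains $S$ and the tubes for all $\theta \in [0,1]$. For each $i$, choose a $7$-dimensional rational polytope $M_i$ in the interior of $C_i \cap \Delta_o$, and let $p_i$ be the barycenter of $\beta_{M_i}$. For convex $g$ we write $g_i = g - a_i \geq 0$. The functional
$$N_i(g) = \int \beta_{M_i}(b) \left( g(b) - g\Big(\frac{b + p_i}{2}\Big) \right) db = \int n_i\, g\, db$$
has a rational PL density $n_i$ and vanishes on affine functions. It satisfies $N_i(g) \geq \frac12 \int \beta_{M_i} g_i$. A convex function is bounded above by its averages over balls. So on any given compact subset of the interior of $M_i$, the function $g_i$ is bounded by a fixed multiple of $N_i(g)$.

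For $r \geq 0$, let $Y_r = \max(r, b_1, \dots, b_7, -\sum b_a)$. For $r > 0$ this function is regular, and the normal fan of its epigraph does not depend on $r$. The function $Y_r - Y_0$ is supported in the simplex $\{Y_0 \leq r\}$, has barycenter $0$, and has integral $\gamma r^8$ for a rational $\gamma > 0$. Choose affinely independent rational points $q_{i0}, \dots, q_{i7}$ and a rational $r > 0$ such that the simplices $q_{ia} + \{Y_0 \leq 9r\}$ lie in the interior of $M_i$. For $|\tau| < r$, put
$$Z_\tau = \sum_{j=1}^8 (-1)^j \binom{7}{j-1} \left( Y_{jr + \tau} - Y_{jr} \right)\ .$$
The seventh difference of an eighth power is affine, and therefore
\begin{equation}\label{linear}
\int l\, Z_\tau\, db = 8!\, \gamma\, r^7\, \tau\, l(0) \qquad \text{for every affine function } l\ .
\end{equation}
For parameters $\tau = (\tau_{ia})$ with $|\tau_{ia}| < r$, let
$$\zeta_i(b) = \sum_{a=0}^7 \left( m_{ia} (Y_r - Y_0) + Z_{\tau_{ia}} \right)(b - q_{ia})\ .$$
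Here the rational numbers $m_{ia}$ are determined by requiring that, for $\tau = 0$, the measure $(\ell - 500 + \zeta_i)\, db$ on $C_i \cap \Delta_o$ annihilates affine functions. Fix an integer $R$ such that
\begin{equation}\label{absorb}
R\, N_i(g) \geq \int |\zeta_i|\, g_i\, db
\end{equation}
for all $i$, all $\tau$ and all convex $g$. The weight we shall realize is
$$w(b) = w'(b) + w''(b - \theta \mathbf{v}) + \max(0, \ell(b) - 500) + \sum_i \left( R\, n_i(b) + \zeta_i(b) \right)\ .$$
By Lemma \ref{decomp}, there is an integer $D > 0$ such that, allowing repetitions,
$$D w = \sum_{k=1}^m s_k H_k\ , \qquad s_k = \pm 1\ .$$
Each $H_k$ is of one of three kinds: a fixed regular rational PL function, the translate of such a function by $\theta \mathbf{v}$, or a function $Y_{jr + \tau_{ia}}(\,\cdot - q_{ia})$.

\smallskip
{\it Step 2: the polytope.} Let $Q$ be given by Lemma \ref{fiber} for these signs $s_k$. Let $H_{\max}$ bound all the $|H_k|$ on $2\Delta_o$, for all $\theta$ and $\tau$. Fix a rational $\varepsilon > 0$ such that, for $|t_k| \leq \varepsilon(H_{\max} + 2)$, the lemma applies and $Q(t)$ has the normal fan of $Q$. The remaining choices are made in this order: $\Delta$, a rational number $\eta$, the number $\theta_*$, and finally $\tau$.

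We take for $\Delta$ a smooth rational polytope very close to $\Delta_o$, with $\sigma(\partial \Delta)$ very small. To obtain it, tilt the facets of $\Delta_o$ so that their normals $\pm \mathbf{e}_a$ become $\pm N \mathbf{e}_a + \mathbf{e}_{a+1}$, with indices modulo $7$ and $N$ large. The boundary measure is then $O(1/N)$, and we apply Lemma \ref{cuts}. For a small $\eta > 0$, let
$$\Gamma = \{o + t(q - o) : q \in \partial \Delta,\ 1 - \eta < t \leq 1\}\ .$$
We may assume that this collar is disjoint from $S$, from the tubes and from the $M_i$.

Let first $\theta = 0$ and $\tau = 0$. Since $H_k$ is regular and $\Delta$ is smooth, the singular faces of the epigraph of $H_k|_\Delta$ are compact and lie over $\partial \Delta$. Lemma \ref{cuts} therefore gives a convex function $\tilde H_k$ on $\Delta$ with smooth epigraph, such that $0 \leq \tilde H_k - H_k \leq 1$ and all the new facets lie over $\Gamma$.

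When $\theta$ and $\tau$ vary, we move the facets that come from $H_k$ accordingly and keep the other facets fixed. A change of $\tau$ only moves facets lying over the $M_i$, and it preserves the normal fans on the whole range $|\tau_{ia}| < r$. If $\theta_*$ is small enough, then for $0 \leq \theta \leq \theta_*$ the normal fans are also preserved, and we still have $|\tilde H_k - H_k| \leq 2$ on $\Delta$ and $\tilde H_k = H_k$ outside $\Gamma$. We define
$$Q_{\theta, b} = Q\big(\varepsilon \tilde H_1(b), \dots, \varepsilon \tilde H_m(b)\big)\ .$$
Since the $\tilde H_k$ are convex, $P_\theta$ is a convex polytope. Its support numbers are affine in $(\theta, \tau)$, with rational coefficients.

If $(\varepsilon b, z)$ is a vertex of $P_\theta$, then $z$ is a vertex of $Q_{\theta,b}$. The three normals at $z$ form a basis of $\Z^3$, and at most one of them is special. We use them as coordinates on $\R^3$. Near the vertex, $P_\theta$ is then either the product of $\varepsilon \Delta$ with an octant, or the product of a quadrant with $\varepsilon$ times the epigraph of some $\tilde H_k$. So $P_\theta$ is smooth, and its normal fan is independent of $\theta$ and $\tau$.

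\smallskip
{\it Step 3: integration along the fibers.} For the moment, let $\LL$ denote the functional \eqref{don} with $A$ replaced by $1$. A facet of the epigraph of $\tilde H_k$ with primitive normal $(p, -\mu)$, $\mu \geq 1$, gives two facets of $P_\theta$ with primitive normals $(p, \pm \mu u_k)$. Note that $\mu = 1$ outside $\Gamma$. By Fubini's theorem,
$$\LL(f) = \varepsilon^7 \int_\Delta \left( \int_{\partial Q_{\theta,b}} f\, d\sigma_b - \int_{Q_{\theta,b}} f\, dz \right) db + \varepsilon^6 \int_{\partial \Delta} \left( \int_{Q_{\theta,b}} f\, dz \right) d\sigma\ ,$$
where $\sigma_b$ is the measure $\sigma$ of $\partial Q_{\theta,b}$, divided on each special facet by the corresponding $\mu$. By Lemma \ref{fiber} i),
$$\sigma_b(\partial Q_{\theta,b}) - \vol(Q_{\theta,b}) = 4 \varepsilon D\, (w(b) + \psi(b))\ .$$
The function $\psi$ vanishes outside $\Gamma$, does not depend on $\tau$, and is bounded by a constant $c_1$ independent of $\Delta$ and $\eta$.

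On each fiber, write $f$ as the sum of $g(b)$, a linear function of $z$, and a convex function $\varphi \geq \varphi(0) = 0$. By central symmetry, the linear term contributes nothing. We apply Lemma \ref{fiber} ii) to $\varphi$, noting that only finitely many values of $\mu$ occur. This gives, for some $\kappa' > 0$,
\begin{equation}\label{reduced}
\LL(f) \geq \kappa' \int_{P_\theta} (f - g) + 4 \varepsilon^8 D\, \Lambda(g)\ , \qquad \Lambda(g) = \int_\Delta w\, g\, db + \int_\Delta g\, d\nu\ ,
\end{equation}
where
$$d\nu = \psi\, db + \frac{\vol(Q_{\theta,b})}{4 \varepsilon^2 D}\, d\sigma|_{\partial \Delta}\ .$$
Equality holds in \eqref{reduced} when $f$ does not depend on $z$. The measure $\nu$ is carried by $\Gamma$ and does not depend on $\tau$. It gives no mass to the sets $C_i \cap C_k$ with $i \neq k$, since these lie in hyperplanes through the interior point $o$.

\smallskip
{\it Step 4: the choice of $\tau$.} We require that, for every $i$,
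\begin{equation}\label{balance}
\int_{C_i \cap \Delta} l\, \big( (\ell - 500 + \zeta_i)\, db + d\nu \big) = 0 \qquad \text{for every affine function } l\ .
\end{equation}
By \eqref{linear}, this is a linear system for $\tau$ with a fixed invertible rational matrix. By the choice of the $m_{ia}$, its constant terms are as small as we wish, uniformly in $\theta \leq \theta_*$, provided that $\Delta$ is close enough to $\Delta_o$ and that $\sigma(\partial \Delta)$ and $\eta$ are small enough. We fix $\Delta$ so that the solution satisfies $|\tau_{ia}| < r$ for all small $\eta$.

The constant terms are sums of integrals of polynomials in $(b, \theta)$, with rational coefficients, over the slices $\theta = \mathrm{const}$ of finitely many rational polytopes in $\R^7 \times \R$. For small $\theta > 0$ these slices have constant combinatorial type, and their vertices are affine functions of $\theta$ with rational coefficients. After decreasing $\theta_*$, the $\tau_{ia}$ are therefore polynomials in $\theta \in (0, \theta_*]$ with rational coefficients.

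By \eqref{density} and \eqref{balance},
\begin{equation}\label{lambda}
\Lambda(g) = \JJ_\theta(g) + \sum_i \left( R\, N_i(g) + \int_{C_i \cap \Delta} g_i\, \big( (\ell - 500 + \zeta_i)\, db + d\nu \big) \right)\ .
\end{equation}
This vanishes under the hypotheses of iii). In particular $\LL(1) = 0$, so $A = 1$ and $\LL$ is indeed the Donaldson functional. This proves i) and iii).

\smallskip
{\it Step 5: the choice of $\eta$.} By \eqref{absorb}, the $i$-th term of the sum in \eqref{lambda} is at least
\begin{equation}\label{term}
\int_{C_i \cap \Delta} (\ell - 500)\, g_i\, db + c_2 \int_{C_i \cap \partial \Delta} g_i\, d\sigma - c_1 \int_{C_i \cap \Gamma} g_i\, db\ ,
\end{equation}
where $c_2 > 0$ is independent of $\eta$. Fix $t_0 < t_1 < 1$ such that $\ell > 500$ at all points $o + t(q - o)$ with $q \in \partial \Delta$ and $t \geq t_0$. If $q \in C_i$, these points belong to $C_i$. For $t' \in [t_0, t_1]$ and $t_1 \leq t \leq 1$, convexity and $g_i \geq 0$ give
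$$g_i(o + t(q - o)) \leq g_i(o + t'(q - o)) + g_i(q)\ .$$
We average over $t'$, and integrate over $t \in (1 - \eta, 1]$ and $q \in C_i \cap \partial \Delta$. The result is
$$\int_{C_i \cap \Gamma} g_i\, db \leq c_3\, \eta \left( \int_{C_i \cap \Delta} (\ell - 500)\, g_i\, db + \int_{C_i \cap \partial \Delta} g_i\, d\sigma \right)\ ,$$
where $c_3$ depends only on $\Delta$. Hence, if $\eta$ was chosen small enough, \eqref{term} is at least $\frac12 \int_{C_i \cap \Delta} (\ell - 500)\, g_i\, db$. Together with \eqref{reduced} and \eqref{lambda}, this proves ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the toric manifold defined by the common normal fan of the $P_\theta$, and let $\alpha(\theta) = \alpha_{P_\theta}$. By Proposition \ref{realization} i), $\alpha$ is given by a polynomial with rational coefficients. Since
$$\int_{P_\theta} (f - g) = \frac12 \int_{P_\theta} \big( f(\varepsilon b, z) + f(\varepsilon b, -z) - 2 g(b) \big)\ ,$$
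each term on the right of \eqref{keyineq} is the integral of a non-negative function. So $\LL \geq 0$ on convex functions, and hence $\LL$ vanishes on affine functions. This proves i). Now let $\theta = \theta_e \leq \theta_*$.

Suppose that $e \notin \KK$, and let $g$ be given by Proposition \ref{convex} i). The function $f(\varepsilon b, z) = g(b)$ is continuous, convex and not affine, and $\LL(f) = 0$ by Proposition \ref{realization} iii). After subtracting an affine function, it is normalized and non-zero. By Theorem \ref{criterion}, there is no cscK metric in $\alpha(\theta_e)$.

Suppose that $e \in \KK$ and that there is no cscK metric in $\alpha(\theta_e)$. By Theorem \ref{criterion}, there are normalized functions $f_j$ with $\int_{\partial P_\theta} f_j\, d\sigma = 1$ and $\LL(f_j) \to 0$. By Lemma \ref{compact}, we may assume that they converge to a convex function $f$ on the interior of $P_\theta$. Since $A = 1$, we have $\int_{P_\theta} f = 1$. As $f \geq f(p_o) = 0$, the function $f$ is not affine.

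Put $g(b) = f(\varepsilon b, 0)$. Passing to a subsequence, the supporting affine functions at the points $p_i$ converge as well. We apply \eqref{keyineq} to $f_j$ and use Fatou's lemma. It follows that $\JJ_\theta(g) = 0$, that $g$ is affine on the intersection of each $C_i$ with the interior of $\Delta$, and that
$$f(\varepsilon b, z) = 2 g(b) - f(\varepsilon b, -z)\ .$$
By Proposition \ref{convex} ii), $g$ is affine. The last identity then shows that $f$ is concave as well as convex, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Let $n = 10$, and apply Theorem \ref{main} to a recursively enumerable set $\KK$ that is not decidable. Clearing the denominators of $\alpha(\theta_e)$, one computes from $e$ an ample line bundle $L_e$ on $X$, for all large $e$. The class $c_1(L_e)$ contains a cscK metric if and only if $e \in \KK$. An algorithm as in i) would therefore decide $\KK$.

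If the cscK classes formed a semialgebraic set, its preimage under $\alpha$ would be a finite union of points and intervals. It would then contain all but finitely many of the $\theta_e$, or only finitely many of them. This is impossible, since $\KK$ and its complement are both infinite.

The Futaki invariant of $\alpha(\theta_e)$ vanishes, so the same arguments apply to extremal metrics. For $n > 10$, we replace $X$ by $X \times (\C P^1)^{n-10}$ and $P_\theta$ by $P_\theta \times [0,1]^{n-10}$. If $e \in \KK$, a product metric is cscK. If $e \notin \KK$, the Donaldson functional of the product still vanishes on the function $g$ used above.
\end{proof}

\begin{rem}
Let $\KK$ be undecidable. Then $\LL(f) > 0$ for every continuous, convex, semialgebraic and non-affine function $f$ on any of the $P_\theta$. In particular, for $e \notin \KK$ the obstruction is not detected by any piecewise linear function, even one with irrational coefficients. Indeed, suppose that $\LL(f) = 0$. By \eqref{keyineq} and the proof of Proposition \ref{convex} ii), there would be a number $t \neq 0$ and a continuous semialgebraic split function $E$ with $E = t c_j$ on each $U_j$. By Proposition \ref{machine}, the semialgebraic function $\theta' \mapsto E(x(\theta'))$ would vanish at $\theta_e$ exactly when $e \notin \KK$, which is impossible.
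\end{rem}

\end{document}
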